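\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introA}{Theorem \ref{flipthm}}
\newtheorem*{introB}{Theorem \ref{charthm}}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exmpl}[thm]{Example}
\newtheorem{qn}[thm]{Question}
\newtheorem*{qn*}{Question}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Poi}{\mathcal{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}

\begin{document}

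\title[Connected flips and amenability]{On connected flips and amenability for II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every separable tracial von Neumann algebra embeds into a separable II$_1$ factor $M$ whose flip lies on a circle subgroup of $\Aut(M\ovt M)$. Hence the hyperfinite factor $R$ is not the only II$_1$ factor whose flip is connected to the identity. This settles a question arising from Popa's work on malleability. We then prove that $R$ is the only weakly exact II$_1$ factor whose tensor square carries an s-malleable deformation. The same conclusion holds without weak exactness if the deformation is differentiable on a generating set. In particular, malleability and s-malleability are different properties of II$_1$ factors.
\end{abstract}

\maketitle

The flip $\sigma(x\otimes y)=y\otimes x$ on the tensor square of a factor $M$ has long been used to recognize $M$. Sakai showed in \cite{sakai} that $\sigma$ is inner only for factors of type I. In his classification of injective factors \cite{connes}, Connes proved that a separable II$_1$ factor has approximately inner flip exactly when it is the hyperfinite factor $R$. The flip acquired a second role with Popa's discovery of \emph{malleability} \cite{popabern,popastrong}. For $M=R$ one can move $M\otimes 1$ onto $1\otimes M$ along a continuous path of automorphisms, and such paths are the starting point of deformation/rigidity theory for Bernoulli shifts.

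The usual path for $R$ consists of approximately inner automorphisms, so Connes's theorem rules out a path of that kind for every other II$_1$ factor. In this article we consider arbitrary paths. The basic question comes from Popa's discussion of malleability.

\begin{qn*}[cf.\ \cite{popaicm}]
Let $M$ be a separable II$_1$ factor whose flip is connected to the identity in $\Aut(M\ovt M)$. Must $M$ be isomorphic to $R$? What if the path is a one-parameter group?
\end{qn*}

\noindent We know of no earlier example other than $R$. For Bernoulli shifts with a general base, Ioana \cite{ioana} introduced a weaker form of malleability as a substitute. Results on non-amenable factors have pointed toward rigidity: for instance, Isono--Marrakchi \cite{isomar} showed that a separable full factor has only countably many tensor decompositions up to stable unitary conjugacy. Our first theorem answers both parts of the question in the negative.

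\begin{introA}
Every separable tracial von Neumann algebra $Q$ embeds into a separable II$_1$ factor $M_Q$ for which there is a continuous action $\alpha:\mb{R}/2\mb{Z}\to\Aut(M_Q\ovt M_Q)$ with $\alpha_1=\sigma$. If $Q$ is weakly exact, has the Haagerup property, or is Connes embeddable, then the same holds for $M_Q$.
\end{introA}

\noindent The factor $M_Q$ is a noncommutative Poisson suspension. This construction is not new: it comes from characters studied by Voiculescu \cite{voiculescu} and Enomoto--Izumi \cite{enoizu}, and it was developed in general by Chen--Junge \cite{chenjunge}. We apply it to a properly infinite algebra with diffuse center. The result is a factor, and the center of the original algebra survives as a continuous family of tensor decompositions along which one can slide.

Popa's arguments often use a stronger property, called \emph{s-malleability}, which asks in addition for an involution that fixes $M\otimes 1$ pointwise and reverses the direction of the path (see Definition \ref{maldef}). Our second theorem shows that this involution changes the answer.

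\begin{introB}
For a separable II$_1$ factor $M$ the following are equivalent.
\begin{enumerate}
\item $M\cong R$;
\item $M$ is weakly exact and s-malleable;
\item $M$ has an s-malleable deformation $(\alpha,\beta)$ such that, for every $y$ in some generating subset of $M$, $\|\alpha_t(y\otimes 1)-y\otimes 1\|_2=o(|t|^{1/2})$ as $t\to0$.
\end{enumerate}
\end{introB}

\noindent Weakly exact factors include all subfactors of von Neumann algebras of exact groups. We do not know whether weak exactness can be omitted from (2); see Question \ref{openq}.

The standard way to exploit s-malleability is to obtain uniform convergence of the deformation from property (T) or spectral gap \cite{popastrong,popagap}. Neither is available for a general non-amenable factor. We work instead with the $M$-bimodule determined by $\alpha_{1/n}$. Because $M$ is a factor, its $n$th tensor power is weakly contained in the coarse bimodule. The involution and weak exactness allow us to lower this exponent, one step at a time, from $n$ to $1$. Letting $n\to\infty$ then gives amenability.

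We end with examples on the role of the hypotheses, a consequence for group actions, and some questions.

\section{Preliminaries}

Apart from biduals, all von Neumann algebras have separable predual. A \emph{tracial} von Neumann algebra comes with a faithful normal tracial state $\tau$ and the norm $\|x\|_2=\tau(x^*x)^{1/2}$. Embeddings and automorphisms of tracial von Neumann algebras are unital and trace preserving, and $\Aut(M)$ carries the topology of pointwise $\|\cdot\|_2$-convergence. We write $\odot$ for the algebraic tensor product and $\ovt$ for the von Neumann algebra tensor product.

\subsection{Malleability}

The following notions are due to Popa \cite{popabern,popastrong}. We use the tensor square formulation of \cite[Definition 3.1]{vaes}, with trivial acting group.

\begin{dfn}\label{maldef}
Let $M$ be a tracial von Neumann algebra.
\begin{enumerate}
\item A \emph{malleable deformation} of $M$ is a continuous homomorphism $\alpha:\mb{R}\to\Aut(M\ovt M)$ such that $\alpha_1(x\otimes1)=1\otimes x$ for all $x\in M$.
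\item An \emph{s-malleable deformation} of $M$ is a pair $(\alpha,\beta)$, where $\alpha$ is a malleable deformation and $\beta\in\Aut(M\ovt M)$ satisfies
\[\beta^2=\id,\qquad \beta(x\otimes1)=x\otimes1,\qquad \beta\alpha_t=\alpha_{-t}\beta\qquad(x\in M,\ t\in\mb{R}).\]
\end{enumerate}
We call $M$ \emph{malleable}, respectively \emph{s-malleable}, if it has such a deformation.
\end{dfn}

\noindent The same words are used in the literature for deformations inside other overalgebras, such as $M*M$. In this article the overalgebra is always $M\ovt M$.

\subsection{Bimodules}

Let $N$ and $P$ be tracial von Neumann algebras. An \emph{$N$-$P$ bimodule} is a Hilbert space $H$ with commuting normal unital actions of $N$ and $P^\op$. It determines a representation $\pi_H$ of $N\otimes_{\max}P^\op$, and each $\xi\in H$ determines a positive functional
\[\omega_\xi(x\otimes p^\op)=\langle x\xi p,\xi\rangle.\]
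We write $H\prec K$ if $\|\pi_H(z)\|\le\|\pi_K(z)\|$ for all $z$, or equivalently if $\ker\pi_K\subset\ker\pi_H$. We call $H$ \emph{weakly coarse} if $\|\pi_H(z)\|\le\|z\|_{\min}$ for all $z\in N\odot P^\op$. Both relations are preserved when the right action is restricted to a subalgebra or composed with an automorphism.

We will recognize $R$ by the following form of Connes's theorem.

\begin{thm}[{\cite[Theorem 5.1]{connes}}]\label{connesthm}
A II$_1$ factor $M$ is isomorphic to $R$ if and only if
\[\Big|\sum_i\tau(x_iy_i)\Big|\le\Big\|\sum_i x_i\otimes y_i^\op\Big\|_{\min}\]
for all finite families $x_i,y_i\in M$.
\end{thm}

\subsection{Weak exactness}

\begin{dfn}[\cite{kirchberg}; see {\cite[Definition 1]{ozawawe}}]\label{wedef}
A von Neumann algebra $N$ is \emph{weakly exact} if the following holds. Whenever $J$ is a closed ideal in a unital $C^*$-algebra $D$ and $\pi$ is a representation of $N\otimes_{\min}D$ that is normal on $N$ and vanishes on $N\odot J$, the induced representation of $N\odot(D/J)$ is min-continuous.
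\end{dfn}

\noindent Passing to conjugate representations shows that $N^\op$ is weakly exact when $N$ is. The algebra $L(\Gamma)$ is weakly exact if and only if the group $\Gamma$ is exact \cite[Corollary 3]{ozawawe}.

\begin{prop}[{\cite[Proposition 4]{ozawawe}}]\label{ozawaprop}
Let $N$ be weakly exact, let $D$ be a unital $C^*$-algebra, and let $\pi$ be a representation of $N\otimes_{\min}D$ that is normal on $N$. Then the binormal extension $\hat\pi$ of $\pi$ to $N\odot D^{**}$ is min-continuous.
\end{prop}

This lets one test weak coarseness on a dense subalgebra, much as local reflexivity does in \cite{ozawasolid}.

\begin{lem}\label{dense}
Let $H$ be an $N$-$P$ bimodule with $N$ weakly exact, and let $P_0\subset P$ be a weakly dense unital $C^*$-subalgebra. If $\pi_H$ is min-continuous on $N\odot P_0^\op$, then $H$ is weakly coarse.
\end{lem}

\begin{proof}
Put $D=P_0^\op$, and let $q:D^{**}\to P^\op$ be the normal surjection extending the inclusion. The kernel of $q$ is a direct summand of $D^{**}$, so there is a possibly non-unital $*$-homomorphism $s:P^\op\to D^{**}$ with $qs=\id$. The binormal extension of $\pi_H|_{N\odot D}$ is $\hat\pi=\pi_H\circ(\id\otimes q)$, and it is min-continuous by Proposition \ref{ozawaprop}. Hence so is $\pi_H=\hat\pi\circ(\id\otimes s)$.
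\end{proof}

Finally we record some known permanence properties.

\begin{prop}\label{perm}
Consider the classes of tracial von Neumann algebras that are weakly exact, that have the Haagerup property, and that are Connes embeddable. Each class contains the amenable algebras and is closed under von Neumann subalgebras, tensor products, and weak closures of increasing unions.
\end{prop}

\noindent For weak exactness see \cite{ozawawe}, \cite[Corollary 14.2.5]{brownozawa}, and \cite[Proposition 4.1.2]{isono}. For the Haagerup property see \cite{jolissaint}. For Connes embeddability the assertions follow at once from the description by matrix approximation of moments.

\section{Poisson suspensions and the flip question}

Let $N$ be a von Neumann algebra with a faithful normal semifinite trace $\Tr$, and put $\|x\|_1=\Tr(|x|)$. Consider the group
\[\mc{G}(N)=\{u\in\mc{U}(N):\|u-1\|_1<\infty\}\]
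with the metric $\|u-v\|_1$. It is separable because $L^1(N)=N_*$ is. The function
\[\chi(u)=\exp(\Tr(u-1))\]
on $\mc{G}(N)$ is conjugation invariant. It is also positive definite, by the Schur product theorem and the identity
\[\chi(v^*u)=\overline{\chi(v)}\,\chi(u)\exp\big(\Tr((v-1)^*(u-1))\big).\]

\begin{dfn}[cf.\ \cite{chenjunge,enoizu}]
Let $w$ be the GNS representation of $\chi$. The \emph{Poisson suspension} of $(N,\Tr)$ is the tracial von Neumann algebra $\Poi(N)=w(\mc{G}(N))''$, with trace determined by $\tau(w(u))=\chi(u)$.
\end{dfn}

\noindent By uniqueness of the GNS construction, if $S$ is a tracial von Neumann algebra and $\pi:\mc{G}(N)\to\mc{U}(S)$ is a homomorphism with $\tau\circ\pi=\chi$, then $w(u)\mapsto\pi(u)$ extends to an embedding of $\Poi(N)$ onto $\pi(\mc{G}(N))''$. Two cases will be used repeatedly. A $\Tr$-preserving automorphism $\gamma$ of $N$ induces the automorphism $\Poi(\gamma):w(u)\mapsto w(\gamma(u))$. For a projection $e\in N$, the inclusion $\mc{G}(eNe)\subset\mc{G}(N)$ given by $u\mapsto u+1-e$ induces a unital inclusion $\Poi(eNe)\subset\Poi(N)$.

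The next two lemmas contain basic properties of the construction (compare \cite{chenjunge}). We include the short proofs.

\begin{lem}\label{basic}
Let $(N,\Tr)$ be as above.
\begin{enumerate}
\item $\|w(u)-w(v)\|_2^2\le2\|u-v\|_1$ for $u,v\in\mc{G}(N)$. In particular, $\Poi(N)$ has separable predual.
\item If the projections $e_n\in N$ increase to $1$, then $\bigcup_n\Poi(e_nNe_n)$ is weakly dense in $\Poi(N)$.
\item The map $w(u\oplus v)\mapsto w(u)\otimes w(v)$ extends to an isomorphism $\Poi(N\oplus N)\cong\Poi(N)\ovt\Poi(N)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The number $\zeta=\Tr(v^*u-1)$ has $\re\zeta\le0$. Therefore
\[\|w(u)-w(v)\|_2^2=2\re(1-e^\zeta)\le2|\zeta|\le2\|u-v\|_1.\]

(2) Write $u\in\mc{G}(N)$ as $e^{ih}$ with $h=h^*$ and $\|h\|\le\pi$. Then $|h|\le\frac\pi2|u-1|$, so $\|h\|_1<\infty$ and $\|e_nhe_n-h\|_1\to0$. Duhamel's formula gives
\[\|\exp(ie_nhe_n)-u\|_1\le\|e_nhe_n-h\|_1.\]
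Since $\exp(ie_nhe_n)\in\mc{G}(e_nNe_n)$, the claim follows from (1).

(3) We have $\mc{G}(N\oplus N)=\mc{G}(N)\times\mc{G}(N)$ and $\chi(u\oplus v)=\chi(u)\chi(v)$.
\end{proof}

\begin{lem}\label{finite}
Suppose that $0<c=\Tr(1)<\infty$, and give $N$ the tracial state $\tau_0=c^{-1}\Tr$. Then $\Poi(N)$ embeds into
\[\bigoplus_{k\ge0}N^{\ovt k}\qquad\text{with the trace}\qquad\bigoplus_{k\ge0}e^{-c}\frac{c^k}{k!}\,\tau_0^{\otimes k}.\]
Moreover, $\Poi(N)$ has a central projection $q$ of trace $ce^{-c}$ such that $q\Poi(N)$, with its normalized trace, is isomorphic to $(N,\tau_0)$.
\end{lem}

\begin{proof}
The unitary $\bigoplus_k u^{\otimes k}$ has trace $\exp(c\tau_0(u)-c)=\chi(u)$, which gives the embedding. For $\lambda\in\mb{T}$ it sends $w(\lambda1)$ to $\bigoplus_k\lambda^k$. Hence $q=\int_{\mb{T}}\bar\lambda\,w(\lambda1)\,d\lambda$ belongs to $\Poi(N)$ and is the unit of the summand $k=1$. The elements $qw(u)=u$ generate that summand.
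\end{proof}

When $N$ is a II$_\infty$ factor, $\Poi(N)$ is a factor by \cite{enoizu}. We need the same conclusion in the presence of a center.

\begin{lem}\label{factor}
Let $S$ be a tracial von Neumann algebra, and give $N=S\ovt B(\ell^2)$ the product of $\tau$ and the usual trace. Then $\Poi(N)$ is a factor.
\end{lem}

\begin{proof}
Let $p_n$ be the projection onto the first $n$ basis vectors of $\ell^2$. Put $e_n=1\otimes p_n$ and $f_n=e_{2n}-e_n$. For $u\in\mc{G}(e_nNe_n)$ and $v\in\mc{G}(f_nNf_n)$ we have $uv-1=(u-1)+(v-1)$, and so $\chi(uv)=\chi(u)\chi(v)$. By linearity and normality,
\begin{equation}\label{indep}
\tau(ab)=\tau(a)\tau(b)\qquad\big(a\in\Poi(e_nNe_n),\ b\in\Poi(f_nNf_n)\big).
\end{equation}
Let $s_n\in1\otimes B(\ell^2)$ exchange the first $n$ basis vectors with the next $n$ and fix the others. Then $s_n\in\mc{G}(N)$, and $w(s_n)$ conjugates $\Poi(e_nNe_n)$ onto $\Poi(f_nNf_n)$.

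Now let $z\in\Poi(N)$ be central with $\tau(z)=0$, and let $z_n$ be its conditional expectation onto $\Poi(e_nNe_n)$. By Lemma \ref{basic}(2), $\|z_n-z\|_2\to0$. As $z$ is central, $z_n'=w(s_n)z_nw(s_n)^*$ also converges to $z$. But $\tau(z_n^*z_n')=0$ by \eqref{indep}. Hence $z=0$.
\end{proof}

We can now answer the question from the introduction.

\begin{thm}\label{flipthm}
Every separable tracial von Neumann algebra $Q$ embeds into a separable II$_1$ factor $M_Q$ for which there is a continuous action $\alpha:\mb{R}/2\mb{Z}\to\Aut(M_Q\ovt M_Q)$ with $\alpha_1=\sigma$. If $Q$ is weakly exact, has the Haagerup property, or is Connes embeddable, then the same holds for $M_Q$.
\end{thm}

\begin{proof}
Using Lebesgue measure on $[0,1)$, set
\[N=L^\infty[0,1)\ovt Q\ovt B(\ell^2),\qquad M_Q=\Poi(N).\]
By Lemmas \ref{basic}(1) and \ref{factor}, $M_Q$ is a finite factor with separable predual.

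We first embed $Q$. Since $e^{-1}>1/3$, there is a $c\in(0,1)$ with $ce^{-c}=1/3$. The projection $f=1_{[0,c)}\otimes1\otimes p_1$ has trace $c$, and $fNf\cong L^\infty[0,c)\ovt Q$. Lemma \ref{finite}, applied to $fNf$, gives a projection $q\in M_Q$ of trace $1/3$ and an embedding of $L^\infty[0,c)\ovt Q$ into $qM_Qq$, for the normalized traces. In particular, $M_Q$ is infinite dimensional and hence of type II$_1$. As $M_Q\cong\mb{M}_3\otimes qM_Qq$, the algebra $Q$ embeds into $M_Q$.

Next we construct $\alpha$. Let
\[\widetilde N=L^\infty(\mb{R}/2\mb{Z})\ovt Q\ovt B(\ell^2),\]
where the circle has Lebesgue measure of total mass $2$. Let $\gamma_t$ be the trace preserving automorphism of $\widetilde N$ given by translation by $t$. Identifying $[1,2)$ with $[0,1)$ by translation, we get $\widetilde N=N\oplus N$ and $\gamma_1(a\oplus b)=b\oplus a$. By Lemma \ref{basic}(3), $\alpha_t=\Poi(\gamma_t)$ defines an action of $\mb{R}/2\mb{Z}$ on $\Poi(\widetilde N)=M_Q\ovt M_Q$, and
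\[\alpha_1(w(u)\otimes w(v))=w(v)\otimes w(u)\qquad(u,v\in\mc{G}(N)).\]
Thus $\alpha_1=\sigma$. Translation is strongly continuous on
\[L^1(\widetilde N)=L^1\big(\mb{R}/2\mb{Z};L^1(Q\ovt B(\ell^2))\big).\]
So by Lemma \ref{basic}(1), $t\mapsto\alpha_t(w(u))$ is $\|\cdot\|_2$-continuous for each $u\in\mc{G}(\widetilde N)$. These unitaries span a dense subspace, and therefore $\alpha$ is continuous.

Finally, suppose that $Q$ belongs to one of the three classes of Proposition \ref{perm}. With $e_n=1\otimes1\otimes p_n$, the algebra $N_n=e_nNe_n=L^\infty[0,1)\ovt Q\ovt\mb{M}_n$ belongs to the same class, and so does its infinite tensor power $N_n^{\ovt\infty}$. By Lemma \ref{finite} we have embeddings
\[\Poi(N_n)\subset\bigoplus_{k\ge0}N_n^{\ovt k}\subset\ell^\infty(\mb{Z}_{\ge0})\ovt N_n^{\ovt\infty},\]
where $\mb{Z}_{\ge0}$ carries the Poisson distribution of mean $n$. Hence each $\Poi(N_n)$ is in the class, and so is $M_Q$ by Lemma \ref{basic}(2).
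\end{proof}

\begin{cor}\label{many}
There are uncountably many pairwise non-isomorphic non-amenable separable II$_1$ factors whose flip lies on a continuous one-parameter group of automorphisms. One of them is weakly exact, has the Haagerup property, and is Connes embeddable.
\end{cor}

\begin{proof}
If the factors $M_Q$ fell into countably many isomorphism classes, the tensor product of a set of representatives would be a separable II$_1$ factor containing every separable II$_1$ factor. Ozawa proved that there is no such factor \cite{ozawauniv}. At most one of the classes is amenable. For the second assertion take $Q=L(\mb{F}_2)$; the factor $M_Q$ is non-amenable because it contains $Q$.
\end{proof}

\section{A characterization by s-malleability}

Throughout this section $M$ is a II$_1$ factor, $P=M\ovt M$, and $E=\id\otimes\tau:P\to M$.

\subsection{Bimodules attached to automorphisms}

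\begin{dfn}
For an $M$-$M$ bimodule $G$, let $G^+$ be the $M$-$P$ bimodule $G\otimes L^2(M)$ with actions
\[x(\eta\otimes\zeta)(a\otimes b)=x\eta a\otimes\zeta b.\]
For an $M$-$P$ bimodule $W$, let $W^-$ be the $M$-$M$ bimodule obtained by restricting the right action to $M\otimes1$. For $\theta\in\Aut(P)$, let $W_\theta$ be $W$ with the right action $(\xi,p)\mapsto\xi\theta(p)$. Finally, put
\[T_\theta G=\big((G^+)_\theta\big)^-.\]
\end{dfn}

\noindent So $T_\theta G$ is the space $G\otimes L^2(M)$, on which $y\in M$ acts from the right through $\theta(y\otimes1)$. (It is the Connes tensor product of $G$ with $T_\theta L^2(M)$, but we will not need this.) Note that $(W_\theta)_{\theta'}=W_{\theta\theta'}$. For $\eta\in G$, $x\in M$, and $p\in P$, we have in $G^+$
\begin{equation}\label{coef}
\langle x(\eta\otimes1)p,\eta\otimes1\rangle=\langle x\eta E(p),\eta\rangle.
\end{equation}
Indeed, both sides are normal in $p$ and agree on elementary tensors.

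The first lemma is a relative form of the familiar fact that the coarse bimodule of a factor is weakly contained in the trivial one.

\begin{lem}\label{replace}
For every $M$-$P$ bimodule $W$ we have $(W^-)^+\prec W$. In particular,
\begin{equation}\label{key}
(T_\theta G)^+\prec(G^+)_\theta
\end{equation}
for every $M$-$M$ bimodule $G$ and every $\theta\in\Aut(P)$.
\end{lem}

\begin{proof}
Fix $\xi\in W$ and $z=\sum_{i=1}^m x_i\otimes p_i^\op$. For a unitary $u\in1\otimes M$,
\begin{equation}\label{avg}
\Big|\sum_i\langle x_i\xi\,up_iu^*,\xi\rangle\Big|=|\omega_{\xi u}(z)|\le\|\xi\|^2\|\pi_W(z)\|.
\end{equation}
Consider the $\|\cdot\|_2$-closed convex hull of the tuples $(up_iu^*)_{i=1}^m$, a bounded subset of $P^m$. Its element of least $\|\cdot\|_2$-norm is fixed under conjugation by every such $u$. Since $M$ is a factor, the entries of this element lie in $(1\otimes M)'\cap P=M\otimes1$. Applied entrywise, $E$ is constant on the hull, so this element is $(E(p_i)\otimes1)_{i=1}^m$. Taking convex combinations in \eqref{avg}, and using normality of the right action and \eqref{coef}, we find that the vector $\xi\otimes1$ of $K=(W^-)^+$ satisfies
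\[|\omega_{\xi\otimes1}(z)|\le\|\xi\|^2\|\pi_W(z)\|.\]
This extends by continuity to all $z\in M\otimes_{\max}P^\op$. If $z\in\ker\pi_W$, then $\omega_{\xi\otimes1}(a^*z^*za)=0$ for every $a\in M\otimes_{\max}P^\op$. The vectors $\pi_K(a)(\xi\otimes1)$ span a dense subspace of $K$, so $\pi_K(z)=0$. Thus $K\prec W$. For \eqref{key}, take $W=(G^+)_\theta$.
\end{proof}

\begin{lem}\label{power}
Let $\alpha$ be a malleable deformation of $M$, let $n\ge1$, and put $\theta=\alpha_{1/n}$. Then $T_\theta^{\,n}L^2(M)$ is weakly coarse.
\end{lem}

\begin{proof}
Twisting \eqref{key} by $\theta^j$ and restricting to $M\otimes1$ gives $T_{\theta^j}T_\theta G\prec T_{\theta^{j+1}}G$ for every $G$. With $G_k=T_\theta^{\,k}L^2(M)$, it follows that
\[G_n=T_\theta G_{n-1}\prec T_{\theta^2}G_{n-2}\prec\dots\prec T_{\theta^n}G_0=T_{\alpha_1}L^2(M).\]
The last bimodule is $L^2(M)\otimes L^2(M)$ with the actions $x(\eta\otimes\zeta)y=x\eta\otimes\zeta y$, which is the coarse bimodule.
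\end{proof}

\subsection{Lowering the exponent}

The next proposition is the only place where weak exactness enters. It is similar in spirit to the intersection property for relative amenability of Popa--Vaes \cite[Proposition 2.7]{popavaes}, although the proof is different.

\begin{prop}\label{split}
Assume that $M$ is weakly exact. Let $W$ be an $M$-$P$ bimodule such that $W^-$ is weakly coarse and $W\prec G^+$ for some $M$-$M$ bimodule $G$. Then $W$ is weakly coarse.
\end{prop}

\begin{proof}
To keep the three copies of $M$ apart, write $A=M\otimes1$ and $B=1\otimes M$, and reserve the letter $M$ for the algebra acting on the left. Let
\[D=M\otimes_{\max}A^\op,\qquad J=\ker\big(D\to M\otimes_{\min}A^\op\big).\]
On $G^+=G\otimes L^2(M)$, the algebra $D$ acts on the first leg and $B^\op$ acts on the second. So for $z\in M\odot A^\op\odot B^\op$,
\[\|\pi_W(z)\|\le\|\pi_{G^+}(z)\|\le\|z\|_{D\otimes_{\min}B^\op}.\]
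Hence $\pi_W$ defines a representation of $D\otimes_{\min}B^\op$ that is normal on $B^\op$. It vanishes on $J\odot B^\op$ because $W^-$ is weakly coarse. Since $B^\op$ is weakly exact, $\pi_W$ is continuous for the norm of
\[(D/J)\otimes_{\min}B^\op=M\otimes_{\min}(A\otimes_{\min}B)^\op.\]
Now $A\otimes_{\min}B$ is weakly dense in $P$, and the left algebra $M$ is weakly exact. Lemma \ref{dense} finishes the proof.
\end{proof}

We obtain a cancellation law. It may be compared with the fact that a Hilbert space operator $a$ satisfies $ab=0$ whenever $a^*ab=0$.

\begin{lem}\label{cancel}
Assume that $M$ is weakly exact. Let $\theta\in\Aut(P)$, and let $G$ be an $M$-$M$ bimodule. If $T_{\theta^{-1}}T_\theta G$ is weakly coarse, then so is $T_\theta G$.
\end{lem}

\begin{proof}
Put $L=T_\theta G$ and $W=(L^+)_{\theta^{-1}}$. Twisting \eqref{key} by $\theta^{-1}$ gives $W\prec G^+$. Also $W^-=T_{\theta^{-1}}L$ is weakly coarse by assumption. By Proposition \ref{split}, $W$ is weakly coarse. Hence so are $W_\theta=L^+$ and $(L^+)^-$. The last bimodule is a direct sum of copies of $L$.
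\end{proof}

The involution $\beta$ is used only through the following lemma. Given a malleable deformation $\alpha$, define trace preserving unital completely positive maps
\[\varphi_t:M\to M,\qquad\varphi_t(y)=E(\alpha_t(y\otimes1)).\]

\begin{lem}\label{sym}
Let $(\alpha,\beta)$ be an s-malleable deformation of $M$, and let $t\in\mb{R}$.
\begin{enumerate}
\item $T_{\alpha_t}G\cong T_{\alpha_{-t}}G$ for every $M$-$M$ bimodule $G$.
\item $\varphi_t$ extends to a self-adjoint contraction on $L^2(M)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\beta$ fixes $M\otimes1$ pointwise, it preserves the relative commutant $1\otimes M$. So $\beta=\id\otimes\beta_0$ for some $\beta_0\in\Aut(M)$. Moreover,
\begin{equation}\label{reverse}
\beta(\alpha_t(y\otimes1))=\alpha_{-t}(y\otimes1)\qquad(y\in M).
\end{equation}

(1) Let $U$ be the unitary on $L^2(M)$ induced by $\beta_0$. The unitary $V=1\otimes U$ on $G^+$ satisfies $V(x\xi p)=xV(\xi)\beta(p)$. By \eqref{reverse}, it is an isomorphism from $T_{\alpha_t}G$ onto $T_{\alpha_{-t}}G$.

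(2) The map $\varphi_t$ is the compression to $L^2(M\otimes1)$ of the unitary induced by $\alpha_t$ on $L^2(P)$. It is therefore a contraction with adjoint $\varphi_{-t}$. Since $E\beta=E$, equation \eqref{reverse} gives $\varphi_{-t}=\varphi_t$.
\end{proof}

\subsection{The characterization}

We still need an s-malleable deformation of $R$ on the ordinary, ungraded, tensor square. One can be built from $3\times3$ matrices.

\begin{exmpl}\label{Rex}
Let $\delta_1,\delta_2,\delta_3$ be the standard basis of $\mb{C}^3$. On $\mb{C}^3\otimes\mb{C}^3$, let $F$ be the flip unitary and let $Z=1\otimes\operatorname{diag}(1,1,-1)$. Consider the orthonormal vectors
\begin{align*}
\xi_j&=\delta_3\otimes\delta_j,&\eta_j&=\delta_j\otimes\delta_3\qquad(j=1,2),\\
\xi_3&=\tfrac1{\sqrt2}(\delta_1\otimes\delta_2-\delta_2\otimes\delta_1),&\eta_3&=\delta_3\otimes\delta_3.
\end{align*}
Their orthogonal complement $K$ is the symmetric square of $\operatorname{span}\{\delta_1,\delta_2\}$, on which $F=Z=1$. Put $a_1=a_2=\pi/2$ and $a_3=\pi$. Define a one-parameter unitary group by $U_t|_K=1$ and
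\[U_t\xi_j=\cos(a_jt)\xi_j+\sin(a_jt)\eta_j,\qquad U_t\eta_j=-\sin(a_jt)\xi_j+\cos(a_jt)\eta_j.\]
Since $Z\xi_j=\xi_j$ and $Z\eta_j=-\eta_j$ for all $j$, we have $ZU_tZ=U_{-t}$. The unitary $FZ$ sends $\xi_j$ to $\eta_j$ and $\eta_j$ to $-\xi_j$ for $j=1,2$, and it is $-1$ on $\xi_3$ and $\eta_3$. Hence $U_1=FZ$, and $U_1(x\otimes1)U_1^*=1\otimes x$ for $x\in\mb{M}_3$.

Write $R$ as the infinite tensor power of $\mb{M}_3$, so that $R\ovt R$ is the infinite tensor power of $\mb{M}_3\otimes\mb{M}_3$. Then $\alpha_t=\bigotimes_{\mb{N}}\Ad U_t$ and $\beta=\bigotimes_{\mb{N}}\Ad Z$ form an s-malleable deformation of $R$. For $y$ in the algebraic tensor product, $\|\alpha_t(y\otimes1)-y\otimes1\|_2=O(|t|)$.
\end{exmpl}

\begin{thm}\label{charthm}
For a separable II$_1$ factor $M$ the following are equivalent.
\begin{enumerate}
\item $M\cong R$;
\item $M$ is weakly exact and s-malleable;
\item $M$ has an s-malleable deformation $(\alpha,\beta)$ such that, for every $y$ in some generating subset of $M$, $\|\alpha_t(y\otimes 1)-y\otimes 1\|_2=o(|t|^{1/2})$ as $t\to0$.
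\end{enumerate}
\end{thm}

\begin{proof}
By Example \ref{Rex} and Proposition \ref{perm}, (1) implies (2) and (3).

For the converses, let $(\alpha,\beta)$ be an s-malleable deformation of $M$. For $n\ge1$ and $k\ge0$ put
\[G_{n,k}=T_{\alpha_{1/n}}^{\,k}L^2(M).\]
Let $\Omega_k=1\otimes\dots\otimes1$, a unit vector in $G_{n,k}$. By \eqref{coef} and induction on $k$,
\[\langle x\Omega_ky,\Omega_k\rangle=\tau\big(x\,\varphi_{1/n}^k(y)\big)\qquad(x,y\in M).\]
So whenever $G_{n,k}$ is weakly coarse, all finite families $x_i,y_i\in M$ satisfy
\begin{equation}\label{minbound}
\Big|\sum_i\tau\big(x_i\,\varphi_{1/n}^k(y_i)\big)\Big|\le\Big\|\sum_ix_i\otimes y_i^\op\Big\|_{\min}.
\end{equation}
By Lemma \ref{power}, $G_{n,n}$ is weakly coarse for every $n$.

(2) $\Rightarrow$ (1). Fix $n$ and put $\theta=\alpha_{1/n}$. Suppose that $k\ge2$ and that $G_{n,k}$ is weakly coarse. By Lemma \ref{sym}(1),
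\[G_{n,k}=T_\theta G_{n,k-1}\cong T_{\theta^{-1}}G_{n,k-1}=T_{\theta^{-1}}T_\theta G_{n,k-2}.\]
Lemma \ref{cancel} shows that $T_\theta G_{n,k-2}=G_{n,k-1}$ is weakly coarse. Descending from $k=n$, we conclude that $G_{n,1}$ is weakly coarse. Thus \eqref{minbound} holds with $k=1$ for every $n$. Since $\alpha$ is continuous, $\|\varphi_{1/n}(y)-y\|_2\to0$ for all $y\in M$. Letting $n\to\infty$ and applying Theorem \ref{connesthm}, we get $M\cong R$.

(3) $\Rightarrow$ (1). Here we keep $k=n$ and use the estimate behind the quantum Zeno effect \cite{zeno}. The elements $y$ that satisfy the condition in (3) form a unital $*$-subalgebra $M_0\subset M$, which is $\|\cdot\|_2$-dense by assumption. For $s\in[-1,1]$ we have
\[(1-s^n)^2\le2(1-s^n)\le2n(1-s).\]
By Lemma \ref{sym}(2) and the spectral theorem, every $y\in M_0$ therefore satisfies
\[\|y-\varphi_{1/n}^n(y)\|_2^2\le2n\langle y-\varphi_{1/n}(y),y\rangle=n\|\alpha_{1/n}(y\otimes1)-y\otimes1\|_2^2\longrightarrow0.\]
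The maps $\varphi_{1/n}^n$ are $\|\cdot\|_2$-contractions, so $\varphi_{1/n}^n(y)\to y$ for all $y\in M$. Letting $k=n\to\infty$ in \eqref{minbound}, we again get $M\cong R$ from Theorem \ref{connesthm}.
\end{proof}

Theorems \ref{flipthm} and \ref{charthm} together separate the two notions of Definition \ref{maldef}.

\begin{cor}\label{separate}
If $Q$ is a non-amenable weakly exact tracial von Neumann algebra, then the II$_1$ factor $M_Q$ is malleable but not s-malleable.
\end{cor}

\section{Concluding remarks}

The deformation of Theorem \ref{flipthm} comes close to satisfying the hypotheses of Theorem \ref{charthm}.

\begin{rmk}
The reflection $s\mapsto1-s$ of $\mb{R}/2\mb{Z}$ preserves each half of the circle. It induces an involution of $M_Q\ovt M_Q$ that preserves $M_Q\otimes1$ and conjugates $\alpha_t$ to $\alpha_{-t}$. So in condition (2) of Theorem \ref{charthm} it is essential that $\beta$ fix $M\otimes1$ pointwise, and not merely as a set.
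\end{rmk}

Factoriality is essential as well. It was used in Lemma \ref{replace}, and without it s-malleability does not restrict the algebra in any comparable way.

\begin{exmpl}
Let $Q$ be any tracial von Neumann algebra, and let $M=L^\infty(\mb{R},\mu)\ovt Q$ with $\mu$ the standard Gaussian measure. Then $M\ovt M=L^\infty(\mb{R}^2,\mu^2)\ovt Q\ovt Q$. Let $r_t$ be the automorphism given by rotating $\mb{R}^2$ through the angle $\pi t/2$, oriented so that $r_1(f\otimes1)=1\otimes f$ for $f\in L^\infty(\mb{R},\mu)$. Let $\kappa$ act as the flip of $Q\ovt Q$ over the set $X=\{(s_1,s_2):|s_2|>|s_1|\}$ and as the identity elsewhere. Put $\alpha_t=\kappa r_t\kappa$, and let $\beta$ be induced by $(s_1,s_2)\mapsto(s_1,-s_2)$.

A quarter turn exchanges $X$ with its complement up to a null set, so $\alpha_1$ is $r_1$ followed by the flip of $Q\ovt Q$. Also $\beta$ commutes with $\kappa$ and conjugates $r_t$ to $r_{-t}$. Hence $(\alpha,\beta)$ is an s-malleable deformation of $M$.
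\end{exmpl}

Malleability was introduced for group actions, where $\alpha$ and $\beta$ are required to commute with the diagonal action on $M\ovt M$. Applying the deformation of Theorem \ref{flipthm} in each coordinate shows that, for any countable group, the Bernoulli shift with base $M_Q$ is malleable. So the Bernoulli shift with an arbitrary base $Q$ is contained in a malleable Bernoulli shift on a II$_1$ factor. By Theorem \ref{charthm}, on the other hand, no action on a non-amenable weakly exact II$_1$ factor is s-malleable in the tensor square sense.

One case is left open by Theorem \ref{charthm}.

\begin{qn}\label{openq}
Is every separable s-malleable II$_1$ factor isomorphic to $R$?
\end{qn}

\noindent A counterexample could not be weakly exact, and none of its s-malleable deformations could be differentiable on a generating set. A proof of Lemma \ref{cancel} for arbitrary II$_1$ factors would give a positive answer.

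It also remains to describe the factors with connected flip, now that the class is known to be large.

\begin{qn}
If the flip of a separable II$_1$ factor $M$ is connected to the identity, must $M$ be McDuff? Can $M$ be the von Neumann algebra of a non-amenable group?
\end{qn}

\end{document}
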